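\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Blow-up in the two-dimensional 4-wave kinetic equation]
{Blow-up without Condensation\\ in the Two-dimensional 4-wave Kinetic Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the global regularity problem for the spatially homogeneous
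4-wave kinetic equation of the cubic Schr\"odinger equation in two
dimensions, where condensation is not expected. We answer it in the negative:
there are nonnegative Schwartz data whose solutions have a finite lifespan
$T^*$ and satisfy
\[
 \lim_{t\uparrow T^*}\|n(t)\|_{L^p(\R^2)}=\infty,\qquad 3/2<p\le\infty .
\]
The data can be arbitrarily small. No condensate forms and no energy is
lost, since $n(t)$ converges as $t\uparrow T^*$ in $L^1$ with every
polynomial weight. The singularity is produced by an infinite sequence of
thin anisotropic bumps at increasing frequencies, in which each generation
amplifies the next one exponentially.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The 4-wave kinetic equation governs the spectrum of weakly nonlinear random
solutions of the cubic Schr\"odinger equation \cite{DNPZ92,Nazarenko11}. In
three dimensions, its bounded solutions can blow up in finite time, and wave
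action can accumulate in a Dirac mass at zero frequency \cite{EV15}.

The two-dimensional equation, which is the basic model of optical
turbulence, behaves differently. The Rayleigh--Jeans spectrum $|k|^{-2}$ is
not integrable at the origin of the plane, so the thermal states can hold any
amount of wave action, and no condensate is expected \cite{CJPPR05,SN21}.
It is then natural to ask whether smooth, rapidly decaying solutions are
global. In this paper, we show that they need not be. We construct Schwartz
solutions that blow up in finite time, and we prove that they do so without
condensation.

\subsection{The model}
Let $n(t,k)\ge0$, $k\in\R^2$, be the wave-action spectrum, and write
$n_l=n(t,k_l)$. With a convenient normalization of time, the equation is
\begin{equation}\label{eq:wke}
 \partial_tn=2\int_{\R^6}\delta(\Sigma)\,\delta(\Omega)
 \bigl[n_1n_2(n_3+n)-n_3n(n_1+n_2)\bigr]\,dk_1\,dk_2\,dk_3,
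\end{equation}
where $\Sigma=k_1+k_2-k_3-k$ and $\Omega=|k_1|^2+|k_2|^2-|k_3|^2-|k|^2$. It
conserves the wave action $\int n\,dk$ and the energy $\int|k|^2n\,dk$. We
do not assume isotropy.

Set $\langle k\rangle=(1+|k|^2)^{1/2}$. We use two weights that grow faster
than every polynomial,
\begin{equation}
 U(k)=\exp\bigl(\log^2\langle k\rangle\bigr),\qquad
 W(k)=\exp\bigl(\tfrac16\log^3\langle k\rangle\bigr),
\end{equation}
and write $U(r)$, $W(r)$ for their values at $|k|=r$. Let $\cB$ be the
Banach space of Borel functions with $\|f\|_{\cB}=\sup_kW(k)^2|f(k)|<\infty$.

\begin{definition}[Smooth datum and lifespan]
A \emph{smooth datum} is a nonnegative function $n_0\in C^\infty(\R^2)$ that
belongs to $\cB$ together with all its derivatives. Its \emph{lifespan} is
the largest $T^*\in(0,\infty]$ such that \eqref{eq:wke} has a solution
$n\in C^1([0,T^*);\cB)$ with $n(0)=n_0$.
\end{definition}

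Every smooth datum is a Schwartz function. By Proposition~\ref{prop:local},
the solution is unique, and it is nonnegative and Schwartz for $t<T^*$.

\subsection{Main results}

\begin{theorem}[Blow-up without condensation]\label{thm:main}
Let $\bar n\in C_c^\infty(\R^2)$ be nonnegative and invariant under rotation
by $\pi/2$; the choice $\bar n=0$ is allowed. For every $\eta>0$, there is a
smooth datum $n_0$ such that
\[
 \int_{\R^2}W|n_0-\bar n|\,dk<\eta,\qquad T^*<\eta,
\]
and the corresponding solution has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For every $3/2<p\le\infty$, $\|n(t)\|_{L^p}\to\infty$ as
$t\uparrow T^*$.
\item There is a function $n^*\in L^1(W\,dk)$ such that
$\int W|n(t)-n^*|\,dk\to0$ as $t\uparrow T^*$. In particular, the limit has
no atom and has the same wave action and energy as $n_0$.
\end{enumerate}
\end{theorem}

\begin{remark}[Small data]
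If $n$ solves \eqref{eq:wke}, so does $cn(c^2t,k)$ for $c>0$. Hence every
neighborhood of zero in the Schwartz space contains nonnegative data with
finite lifespan.
\end{remark}

\begin{remark}[Scope]
Our data are neither isotropic nor compactly supported, and the peaks that we
construct move to infinite frequency as $t\uparrow T^*$. The theorem does not
decide whether isotropic solutions in the plane are global.
\end{remark}

We now describe the mechanism. Equation \eqref{eq:wke} has the form
$\partial_tn=Vn+G$, where $G\ge0$ is a gain term and the potential $V$ is
quadratic in $n$. Consider a \emph{needle}, that is, a bump of length $\ell$,
width $w\ll\ell$, and wave action $\mu$. Up to a logarithm, it deforms itself
at the rate $\mu^2/\ell^2$. Two perpendicular needles at distance $R$ create
a positive potential of size $\mu^2/(Rw)$ at the point where their axes
cross. If $w\ll\ell^2/R$, they amplify a tiny seed at that point by a huge
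factor before their own shape changes. We place four needles at the vertices
of a square so that their axes cross at the vertices of a larger square, and
we take the seeds there to be smaller needles. Repeating this gives
amplitudes that approximately satisfy
\[
 a_{j+1}'=2\kappa_ja_j^2\,a_{j+1},\qquad\kappa_j>0,
\]
and all generations become active in finite time.

The main difficulty comes from the smoothness of the data. Each seed must be
smaller than any fixed power of its width. Collisions also produce a
background, which is amplified together with the seed and could overwhelm it.
We prevent this by an arithmetic choice of the squares: the vertices of a
square stay far from all sums of a bounded number of earlier vertices.

\subsection{Related work}
Escobedo and Vel\'azquez proved finite-time blow-up and condensation for
isotropic solutions in three dimensions, both for the wave kinetic equation
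\cite{EV15} and for the Nordheim equation \cite{EVN15}. Staffilani and Tran
\cite{ST26} treated more general dispersion relations and data. In the
opposite direction, Escobedo and Menegaki \cite{EM26} obtained global
isotropic solutions near the nonsingular Rayleigh--Jeans equilibria in three
dimensions. In dimensions $d\ge3$, Deng and Hani \cite{DH23} derived the
kinetic equation from the Schr\"odinger equation on the whole lifespan of a
Schwartz solution.

Without isotropy, Germain, Ionescu, and Tran \cite{GIT20} proved local
well-posedness in weighted $L^2$ and $L^\infty$ spaces, and noted that their
results extend to every $d\ge2$. Theorem~\ref{thm:main} shows that neither
theory can be made global in the plane. In two dimensions, Ampatzoglou
\cite{A22} proved global existence near vacuum for the spatially
inhomogeneous equation, and Staffilani and Tran \cite{ST25} studied
condensation of non-radial solutions to a 3-wave equation. We know of no
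blow-up result in the literature for \eqref{eq:wke}.

Our starting point is the work of Luo and Liu \cite{LL26} on condensation for
an isotropic quasilinear equation in three dimensions. They isolate the
multiplicative potential in the equation for the density and show that the
wave action at one scale makes it positive at the next scale. A very small
density then grows exponentially, an upper bound for this growth limits the
duration of the step, and the durations are summable. We take this scheme
from \cite[Sections~4 and~5]{LL26}. The positivity of the potential and the
control of the losses there rest on the three-dimensional isotropic kernel
and on convex test functions. We replace these ingredients by the focusing of
needles and by the separation estimate of Section~\ref{sec:separation}.

Generations of resonant rectangles were used for the cubic Schr\"odinger
equation on $\mathbb T^2$ by Colliander, Keel, Staffilani, Takaoka, and Tao
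\cite{CKSTT10}, and a cascade through growing rotated squares appears in
Carles and Faou \cite{CF12}. Blow-up through infinitely many stages, each
triggering the next, is familiar from fluid models \cite{Tao16,CMZ23}. The
norm in Section~\ref{sec:atoms} is a form of the Choquet integral for
one-dimensional Hausdorff content \cite{Adams88}. The proofs below do not
rely on results from these papers.

\subsection{Organization of the paper}
Section~\ref{sec:solutions} collects general estimates for the collision
operator and proves local existence. Section~\ref{sec:data} defines the
initial data and states the kernel estimates for needles, which are proved in
Appendix~\ref{app:kernel}. Section~\ref{sec:density} controls the needles and
the remainder under bootstrap assumptions. Section~\ref{sec:blowup} closes
the bootstrap and proves Theorem~\ref{thm:main}.

\section{Smooth solutions}\label{sec:solutions}

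We identify $\R^2$ with $\mathbb C$, write $y\cdot z$ for the Euclidean
product, and set $y^\perp=\mathrm iy$. The disc of center $y$ and radius
$\rho$ is $D(y,\rho)$. Functions are Borel and defined everywhere, and they
are nonnegative unless the context indicates otherwise.

\subsection{The collision operator}
The conditions $\Sigma=0$, $\Omega=0$ say that $k,k_1,k_3,k_2$ are
consecutive vertices of a rectangle. Thus
\[
 k_1=k+se^{\mathrm i\theta},\qquad
 k_2=k+s'\mathrm ie^{\mathrm i\theta},\qquad k_3=k_1+k_2-k,
\]
with $s,s'\in\R$ and $\theta\in[0,\pi)$. The measure in \eqref{eq:wke} is
$\delta((k_1-k)\cdot(k_2-k))\,dk_1dk_2=ds\,ds'd\theta$. Define
\begin{gather*}
 G[f,g,h](k)=\int_0^\pi\!\iint_{\R^2}f(k_1)g(k_2)h(k_3)\,ds\,ds'd\theta,\\
 A[f,g]=G[f,g,1],\qquad B[f,g]=G[f,1,g].
\end{gather*}
Then $G$ is symmetric in its first two arguments, and \eqref{eq:wke} becomes
\begin{equation}\label{eq:potential-form}
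 \partial_tn=Vn+G[n,n,n],\qquad V=A[n,n]-2B[n,n].
\end{equation}
We also use the fully symmetric forms
\begin{align*}
 \Gamma[f,g,h]&=G[f,g,h]+G[g,h,f]+G[h,f,g],\\
 \Pi[f,g]&=\Gamma[f,g,1]=A[f,g]+B[f,g]+B[g,f].
\end{align*}
For $\sigma\ge1$, let $\Gamma^\sigma$ be $\Gamma$ with the integration
restricted to $|s|,|s'|>\sigma$. Two elementary properties of the measure
will be used repeatedly.
\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=*]
\item The measure $dk\,ds\,ds'd\theta$ is invariant under every relabeling of
the vertices that preserves adjacency. This is visible in \eqref{eq:wke}.
\item Fix $k$ and a second vertex $z$, and call the other vertices $p,p'$.
If $z$ is adjacent to $k$, they run along the lines through $k$ and $z$
perpendicular to $z-k$. If $z$ is opposite to $k$, they are antipodal on the
circle with diameter $[k,z]$. Let $\tau$ be arc length. In both cases,
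$|p-p'|=|z-k|$, the points $p,p'$ move with unit speed perpendicularly to
$p-p'$, and
\[
 ds\,ds'd\theta=|z-k|^{-1}\,dz\,d\tau .
\]
\end{enumerate}
For the last formula, use polar coordinates in the first case, and
$dz=ds\,ds'$, $d\tau=|z-k|\,d\theta$ in the second. Set
\[
 If(k)=\int\frac{f(z)}{|z-k|}\,dz,\qquad X(f)=\sup_\gamma\int_\gamma f\,d\tau,
\]
where $\gamma$ ranges over all lines and circles. Properties (R1) and (R2)
give
\begin{gather}
 \Pi[f,g]\le3X(g)\,If,\qquad \Gamma[f,g,h]\le(\sup h)\,\Pi[f,g],
 \label{eq:pointwise}\\
 \int G[f,g,h]\,dk=\int fB[h,g]\,dk,\qquad
 \int\Gamma[f,g,h]\,dk=\int h\,\Pi[f,g]\,dk.\label{eq:duality}
\end{gather}

\subsection{An atomic norm}\label{sec:atoms}
An \emph{atom} of radius $\rho\in(0,1]$ is a function
$\alpha=\rho^{-1}\mathbf1_{D(y,\rho)}$. Define
\[
 \|f\|_{\cS}=\inf\Bigl\{\sum_lc_l:\ |f|\le\sum_lc_l\alpha_l,\
 c_l\ge0,\ \alpha_l\text{ atoms}\Bigr\}.
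\]
This norm is monotone and countably subadditive. Moreover,
$\|\mathbf1_{D(y,r)}\|_{\cS}\le Cr$ for $r\le10$, and
$\|f\|_{\cS}\le C\sup\langle k\rangle^3|f|$. In particular,
$f\mapsto\|Uf\|_{\cS}$ is continuous on $\cB$, so Minkowski's inequality
applies to time integrals of continuous curves in $\cB$.

\begin{lemma}\label{lem:atoms}
For every $\sigma\ge1$,
\begin{gather}
 \|f\|_1+X(f)+\sup If\le C\|f\|_{\cS},\qquad
 If(k)\le C\langle k\rangle^{-1}\|Uf\|_{\cS},\label{eq:S-controls}\\
 \|\Gamma[f,g,h]\|_{\cS}\le C\|f\|_{\cS}\|g\|_{\cS}\|h\|_{\cS},
 \label{eq:SSS}\\
 \|\Gamma^\sigma[f,g,h]\|_1\le C\|f\|_1\|g\|_1\|h\|_{\cS},
 \label{eq:long-L1}\\
 \|\Gamma^\sigma[f,g,h]\|_{\cS}\le C\|f\|_1\|g\|_{\cS}\|h\|_{\cS}.
 \label{eq:long-S}
\end{gather}
\end{lemma}
\begin{proof}
An atom satisfies $\|\alpha\|_1\le\pi$, $X(\alpha)\le2\pi$, and
$I\alpha\le2\pi$. This gives the first bound in \eqref{eq:S-controls}. The
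second follows by splitting the integral at $|z|=|k|/2$.

For three atoms with largest radius $\rho$, $\Gamma$ is supported in three
discs of radius $3\rho$ and is at most $C/\rho$ by \eqref{eq:pointwise}. This
proves \eqref{eq:SSS}.

For \eqref{eq:long-L1}, use (R1) to fix the vertices carrying $f$ and $g$.
Their distance is at least one, so (R2) gives the bound
$C\|f\|_1\|g\|_1X(h)$.

For \eqref{eq:long-S}, we may assume that $g,h$ are atoms with larger radius
$\rho$ and that $f$ is supported in a square of side $\rho$. Apply (R2) with
$z$ the vertex carrying $f$. It gives $\Gamma^\sigma\le C\rho^{-1}\|f\|_1$,
and the support lies in three discs of radius $4\rho$.
\end{proof}

\subsection{Local existence}
For each weight $Y\in\{U,W,W^2\}$, we have
\begin{equation}\label{eq:weights}
 Y\,G[f,g,h]\le e\,G[Yf,Ug,h]+e\,G[Uf,Yg,h].
\end{equation}
Indeed, suppose that $u=\log\langle k_1\rangle\ge v=\log\langle k_2\rangle$.
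Since $\langle k\rangle^2\le\langle k_1\rangle^2+\langle k_2\rangle^2$, we
have $\log\langle k\rangle\le u+\frac12e^{-2(u-v)}$. The mean value theorem
gives
\[
 \log Y(k)-\log Y(k_1)\le\tfrac12(u+1)^2e^{-2(u-v)}
 \le\tfrac12(v+1)^2\le v^2+1.
\]

\begin{proposition}\label{prop:local}
Every smooth datum has a positive lifespan. The solution is unique, even
among solutions with $\sup_k\langle k\rangle^3|n(t,k)|$ locally bounded in
time, and $n(t)$ is a smooth datum for every $t<T^*$. If $T^*<\infty$, then
$\|n(t)\|_{\cB}$ is unbounded on $[0,T^*)$.
\end{proposition}
\begin{proof}
By \eqref{eq:pointwise}, \eqref{eq:S-controls}, and \eqref{eq:weights}, the
right-hand side of \eqref{eq:potential-form} is a bounded cubic map on $\cB$.
The same holds for the weight $\langle k\rangle^3$, because
$\langle k\rangle^3\le C\langle k_1\rangle^3+C\langle k_2\rangle^3$. The
theory of ordinary differential equations in Banach spaces gives existence,
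uniqueness, the continuation criterion, and smooth dependence on the datum.
The map
\[
 n\longmapsto e^{\int_0^tV}n_0+\int_0^te^{\int_s^tV}G[n,n,n](s)\,ds
\]
is a contraction for short times and preserves nonnegativity, so $n\ge0$.
Finally, $y\mapsto n_0(\cdot+y)$ is smooth with values in $\cB$, and the
equation commutes with translations. Hence all derivatives of $n(t)$ belong
to $\cB$.
\end{proof}

\section{Initial data}\label{sec:data}

Fix an even function $\chi\in C_c^\infty((-1,1))$ that is nonincreasing on
$[0,\infty)$ and has $\chi(0)=1$. From now on, $c,C>0$ depend only on $\chi$
and $\bar n$. All generation indices $i,j$ are at least $J$, where $J$ is a
sufficiently large integer. We write
\[
 P\lesssim_jQ\quad\text{if}\quad P\le(j!)^CQ .
\]

\subsection{Sites and needles}
Set
\begin{equation}\label{eq:parameters}
 \zeta=\frac{6+2\mathrm i}5,\quad R_j=|\zeta|^j,\quad
 \varepsilon_j=e^{-j^2},\quad\ell_j=e^{-j^3},\quad
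 w_j=\varepsilon_j^2\ell_j^2,\quad H_j=\frac{\varepsilon_j}{w_j}.
\end{equation}
The factor $(j!)^C$ absorbs powers of $j$ and $R_j$, and is negligible
compared with any positive power of $\varepsilon_j^{-1}$ or $U(R_j)$. Since
$|\zeta|^2=8/5$ and $\log|\zeta|=0.2350\ldots$, we have, for large $j$,
\begin{equation}\label{eq:scales}
 \ell_{j+1}\le\varepsilon_j^3\ell_j,\qquad H_j^2\ell_j^2w_j=1,\qquad
 U(2R_j)\le\varepsilon_j^{-1/8},\qquad W(2R_j)\le\ell_j^{-1/400}.
\end{equation}

The \emph{sites of generation $j$} are the points of
$\Lambda_j=\{\pm\zeta^j,\pm\mathrm i\zeta^j\}$. We call $x$ and $x^\perp$
\emph{partners}. For $x\in\Lambda_j$, define
\begin{gather*}
 \nu_x=\frac{x}{|x|}\,\frac{1+2\mathrm i}{\sqrt5},\qquad
 |y|_x=\max\Bigl\{\frac{|y\cdot\nu_x|}{\ell_j},
 \frac{|y\cdot\nu_x^\perp|}{w_j}\Bigr\},\qquad
 Q_x=\{k:|k-x|_x\le j^4\},\\
 \varphi_x(k)=\chi\Bigl(\frac{(k-x)\cdot\nu_x}{\ell_j}\Bigr)
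 \chi\Bigl(\frac{(k-x)\cdot\nu_x^\perp}{w_j}\Bigr),\qquad
 N_x=H_j\mathbf1_{Q_x}.
\end{gather*}
Thus $\varphi_x$ is the profile of the needle at $x$, and $N_x$ is an
envelope for it. The boxes $Q_x$ are disjoint. Let
$D_j=\bigcup_{x\in\Lambda_j}D(x,1)$. Finally, set
\[
 Z=\{0\}\cup\{\pm\zeta^{-l},\pm\mathrm i\zeta^{-l}:l\ge0\},
\]
and let $Z_m$ be the set of sums of $3^m$ elements of $Z$. Then
$Z_m\subset Z_{m+1}=Z_m+Z_m-Z_m$ and $\mathrm iZ_m=Z_m$.

\begin{lemma}[Geometry of the sites]\label{lem:geometry}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $x\in\Lambda_j$ and $y=\zeta x$, then, with $r_j=R_j/\sqrt5$,
\[
 x-y=-r_j\nu_x,\qquad x^\perp-y=3r_j\nu_x^\perp,\qquad
 (x+x^\perp-2y)\cdot\nu_y=0 .
\]
\item If $x\in\Lambda_i$ and $x'\in\Lambda_j$ are distinct and $i\le j$, then
$|x-x'|\ge R_j/5$ and $|(x-x')\cdot\nu_{x'}|\ge c|x-x'|$. If they are
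partners, then also $|(x-x')\cdot\nu_{x'}^\perp|\ge c|x-x'|$.
\item For every $m\ge0$, $d_m:=\dist(\zeta,Z_m)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
After a rotation and a dilation, (i) follows from
$\zeta-1=(1+2\mathrm i)/5$, $\zeta-\mathrm i=(6-3\mathrm i)/5$,
$2\zeta-1-\mathrm i=(7-\mathrm i)/5$, and
$\zeta(1+2\mathrm i)=2(1+7\mathrm i)/5$.

For (ii), normalize $x'=1$, so that $x\in Z\setminus\{0,1\}$ and
$1/5\le|x-1|\le2$. We have
\[
 (x-1)\cdot(1+2\mathrm i)=\operatorname{Re}[(1-2\mathrm i)x]-1 .
\]
Since $\zeta^{-1}=(3-\mathrm i)/4$, the values of $(1-2\mathrm i)\zeta^{-l}$
for $l=0,1,2,3$ are, up to a power of $\mathrm i$,
\[
 2+\mathrm i,\qquad\frac{7+\mathrm i}4,\qquad\frac{11-2\mathrm i}8,\qquad
 \frac{31-17\mathrm i}{32}.
\]
For $l\ge4$, the modulus is less than $9/10$. Hence
$|(x-1)\cdot(1+2\mathrm i)|\ge1/32$ for $x\ne1$. The assertion for partners
holds because $-1\pm\mathrm i$ is not parallel to $1+2\mathrm i$.

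For (iii), $Z$ is compact, and so is $Z_m$. The coordinates of every point of
$Z_m$ are dyadic rationals, whereas those of $\zeta$ are not.
\end{proof}

\subsection{Kernel estimates}
The first lemma shows that needles create a small potential, except near the
point where the axes of two partners cross.

\begin{lemma}[Potentials of needles]\label{lem:potentials}
Let $x\in\Lambda_i$ and $x'\in\Lambda_j$ with $i\le j$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\|N_x\|_1\lesssim_i\varepsilon_i\ell_i$,\quad
$\|N_x\|_{\cS}\lesssim_i(\varepsilon_i\ell_i)^{-1}$,\quad and\quad
$IN_x\lesssim_i\varepsilon_i\langle k\rangle^{-1}$.
\item $B[N_x,N_{x'}]+B[N_{x'},N_x]\lesssim_j\varepsilon_i\varepsilon_j$. The
same bound holds for $A[N_x,N_{x'}]$ if $x,x'$ are not partners.
\item $A[N_x,N_{x^\perp}](k)\lesssim_i
\varepsilon_i^2\ell_i\,(w_i+|k-\zeta x|)^{-1}$.
\end{enumerate}
\end{lemma}

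\begin{lemma}[The potential at a crossing]\label{lem:focus}
There is $c_0>0$ such that, with $\kappa_j=c_0/R_j$, the following holds for
$x\in\Lambda_j$ and $y=\zeta x$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $A[N_x,N_{x^\perp}]\le Cj^{12}\kappa_j$ on $D(y,1)$.
\item The function $H_j^2A[\varphi_x,\varphi_{x^\perp}]$ is at most
$(1+C/R_j)\kappa_j$ on $D(y,1)$, and at least $(1-C/R_j)\kappa_j$ at $y$.
\item If $k\in Q_y$ and $g$ is a signed function with
$|g|\le\mathbf1_{Q_{x^\perp}}$, then
\[
 H_j^2\bigl|A[\varphi_x,g](k)-A[\varphi_x,g](y)\bigr|\lesssim_j\varepsilon_j .
\]
The same holds for $A[g,\varphi_{x^\perp}]$ if $|g|\le\mathbf1_{Q_x}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Gain terms]\label{lem:gain}
Let each of $f_1,f_2,f_3$ be an atom or an envelope $N_x$. Suppose that at
least one is an envelope and that they are not all the same envelope. If $j$
is the highest generation that occurs, then
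$\|\Gamma[f_1,f_2,f_3]\|_{\cS}\lesssim_j\varepsilon_j$.
\end{lemma}

These three lemmas are proved in Appendix~\ref{app:kernel}.

\subsection{Choice of the seeds}
Choose a nondecreasing sequence of integers $\omega_j\to\infty$ such that,
for all large $j$,
\begin{equation}\label{eq:omega}
 1\le\omega_j\le\sqrt j,\qquad
 4^{m_j+3}j^4R_j^{-1/100}\le d_{m_j+1},\qquad
 \text{where }m_j=10^4\omega_j .
\end{equation}
This is possible because, by Lemma~\ref{lem:geometry}(iii), any fixed value
of $\omega_j$ satisfies these conditions for all large $j$. The sequence is
chosen before $J$. Define
\[
 \bar a_j=(j!)^3,\qquad a_J(0)=\bar a_J,\qquad
 a_{j+1}(0)=\ell_j^{\omega_j}\quad(j\ge J),
\]
and
\begin{equation}\label{eq:data}
 n_0=\bar n+\sum_{j\ge J}\sum_{x\in\Lambda_j}a_j(0)H_j\varphi_x .
\end{equation}
The derivatives of order $l$ of the terms of generation $j+1$ have $\cB$-norm
at most $C_l\ell_j^{\omega_j-1}w_{j+1}^{-1-l}$, which tends to zero as
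$j\to\infty$. Thus $n_0$ is a smooth datum. By \eqref{eq:scales},
\begin{equation}\label{eq:data-close}
 \int W|n_0-\bar n|\,dk\le C\sum_{j\ge J}\bar a_jW(2R_j)\ell_j\le1/J .
\end{equation}
In the rest of the paper, $n$ is the solution with datum \eqref{eq:data}. By
uniqueness, it is invariant under rotation by $\pi/2$.

\section{Density estimates}\label{sec:density}

\subsection{Decomposition of the solution}
Let $V$ be the potential of $n$. For $x\in\Lambda_j$, define $F_x$ by
\begin{equation}\label{eq:F}
 \partial_tF_x=VF_x+\mathbf1_{Q_x}G[F_x,F_x,F_x],\qquad
 F_x(0)=a_j(0)H_j\varphi_x .
\end{equation}
In Duhamel form with the factor $e^{\int V}$, the Picard iterates starting
from zero increase and are bounded by $n\mathbf1_{Q_x}$. Hence the unique
solution exists on $[0,T^*)$ and satisfies $0\le F_x\le n\mathbf1_{Q_x}$. The
remainder $h=n-\sum_xF_x$ is nonnegative and solves
\begin{equation}\label{eq:h}
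 \partial_th=Vh+S,\qquad h(0)=\bar n,\qquad
 S=G[n,n,n]-\sum_x\mathbf1_{Q_x}G[F_x,F_x,F_x]\ge0 .
\end{equation}
Since $|\partial_tF_x|\le(|V|n+G[n,n,n])\mathbf1_{Q_x}$, the functions
$\sum_xF_x$, $h$, and $S$ are continuous in time with values in $\cB$.
Expanding $n=h+\sum_xF_x$, write
\[
 S=G[h,h,h]+\sum_{j\ge J}S_j,
\]
where $S_j$ collects the terms whose highest generation is $j$. It includes
the terms $\mathbf1_{Q_x^c}G[F_x,F_x,F_x]$ with $x\in\Lambda_j$.

The part of the potential by which generation $j$ amplifies generation $j+1$
is
\[
 P_j=2\sum_{x\in\Lambda_j}\mathbf1_{D(\zeta x,1)}A[F_x,F_{x^\perp}].
\]
It is supported in $D_{j+1}$ and, by symmetry, has the same value
$\lambda_j(t)\ge0$ at the four sites of $\Lambda_{j+1}$. Set
$P_{J-1}=\lambda_{J-1}=0$ and
\[
 V_0=V-\sum_{j\ge J}P_j,\qquad
 a_j(t)=a_j(0)\exp\int_0^t\lambda_{j-1}(s)\,ds .
\]
Each $a_j$ is nondecreasing, and $a_J\equiv\bar a_J$.

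\begin{definition}[Admissible time]
A time $t<T^*$ with $0\le t\le1/J$ is \emph{admissible} if, for all $j\ge J$
and $x\in\Lambda_j$,
\begin{gather}
 a_j(t)\le\bar a_j,\label{eq:H1}\\
 \int_0^t\sup_{Q_x}|V-\lambda_{j-1}|\,ds\le j^{-21},\label{eq:H2}\\
 \sup_{s\le t}\|Uh(s)\|_{\cS}\le3\|U\bar n\|_{\cS}+1 .\label{eq:H3}
\end{gather}
\end{definition}

In the rest of this section, $t$ is admissible and all estimates hold on
$[0,t]$. The constants do not depend on $t$ or $J$. By \eqref{eq:H1}, factors
$a_i$ with $i\le j+1$ can be absorbed in $\lesssim_j$.

\subsection{Shape and growth of the needles}

\begin{lemma}\label{lem:shape}
For $j\ge J$ and $x\in\Lambda_j$,
\begin{gather}
 |F_x-a_jH_j\varphi_x|\le j^{-20}a_je^{-|k-x|_x}N_x,\qquad
 F_x\le4a_je^{-|k-x|_x}N_x,\label{eq:shape}\\
 \kappa_ja_j^2\le\lambda_j\le\sup P_j\le3\kappa_ja_j^2,\qquad
 \int_0^t\lambda_j\,ds\le j^4,\label{eq:rate}\\
 \int_0^t(\sup P_j-\lambda_j)\,ds\le1,\qquad
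 \int_0^t\sup_{Q_{\zeta x}}|P_j-\lambda_j|\,ds\le Cj^{-24}.\label{eq:flat}
\end{gather}
Moreover, for $s\le t$,
\begin{equation}\label{eq:dormant}
 a_j(s)\le1\quad\Longrightarrow\quad a_i(s)\le2a_i(0)\le1
 \quad\text{for all }i>j .
\end{equation}
\end{lemma}
\begin{proof}
\noindent\textit{Step 1. The shape.}
The function $u=F_x/(a_jH_j)$ satisfies $u(0)=\varphi_x$ and
\[
 \partial_tu=(V-\lambda_{j-1})u+a_j^2H_j^2\mathbf1_{Q_x}G[u,u,u].
\]
Let $\|u\|_*=\sup e^{|k-x|_x}|u(k)|$, so that $\|\varphi_x\|_*\le e$. Since
$|k-x|_x\le\sum_{l=1}^3|k_l-x|_x$, Lemma~\ref{lem:potentials}(ii) gives
\begin{equation}\label{eq:self}
 H_j^2G[u,u,u]\le\|u\|_*^3\,e^{-|k-x|_x}A[N_x,N_x]
 \lesssim_j\varepsilon_j^2\|u\|_*^3\,e^{-|k-x|_x}.
\end{equation}
As long as $\|u\|_*\le4$, \eqref{eq:H2} therefore yields
$\|u-\varphi_x\|_*\le4j^{-21}+(j!)^C\varepsilon_j^2\le j^{-20}$. By
continuity, this holds on $[0,t]$, which proves \eqref{eq:shape}.

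\smallskip
\noindent\textit{Step 2. The growth rate.}
Write $F_x=a_jH_j(\varphi_x+g_x)$, where $|g_x|\le j^{-20}\mathbf1_{Q_x}$,
and expand $A[F_x,F_{x^\perp}]$ on $D(\zeta x,1)$. By
Lemma~\ref{lem:focus}(i), the terms linear in $g_x,g_{x^\perp}$ are bounded
by $Cj^{-8}\kappa_ja_j^2$, and the quadratic term by $Cj^{-28}\kappa_ja_j^2$.
Lemma~\ref{lem:focus}(ii) shows that both $\lambda_j$ and $\sup P_j$ equal
$(2+O(j^{-8}))\kappa_ja_j^2$. Applying Lemma~\ref{lem:focus}(iii) to all
terms except the quadratic one, we also obtain
\[
 \sup_{Q_{\zeta x}}|P_j-\lambda_j|\le Cj^{-28}\kappa_ja_j^2 .
\]
By \eqref{eq:H1} for generation $j+1$ and \eqref{eq:omega},
\[
 \int_0^t\lambda_j\,ds=\log\frac{a_{j+1}(t)}{a_{j+1}(0)}
 \le\log\bar a_{j+1}+j^{7/2}\le j^4 .
\]
This proves \eqref{eq:rate} and \eqref{eq:flat}.

If $a_j(s)\le1$, then $\lambda_j\le3\kappa_j\le1/2$ on $[0,s]$, so
$a_{j+1}(s)\le2a_{j+1}(0)\le1$. Induction gives \eqref{eq:dormant}.
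\end{proof}

\subsection{The potential and the source}

\begin{lemma}\label{lem:source}
For every $j\ge J$ and every $f\ge0$,
\begin{gather}
 |V_0|\le C\langle k\rangle^{-1/2},\qquad B[Un,Un]\le C,\label{eq:V0}\\
 \|G[f,n,n]\|_1\le C\|f\|_1,\qquad
 \|G[f,n,n]\|_{\cS}\le C\|f\|_{\cS},\label{eq:linear}\\
 \|S_j\|_1\lesssim_ja_j\ell_j,\qquad
 \|S_j\|_{\cS}\lesssim_ja_j\varepsilon_j,\qquad
 \|US_j\|_{\cS}\lesssim_j\varepsilon_j^{3/4},\label{eq:Sj}\\
 \|P_jh\|_1\lesssim_ja_j\ell_j^2,\qquad
 \|P_jh\|_{\cS}\lesssim_ja_j/U(R_j),\label{eq:Ph}\\
 \int W\,(n+|\partial_tn|)\,dk\le C.\label{eq:moment}
\end{gather}
\end{lemma}
\begin{proof}
We use $F_x\le4a_jN_x$, $\|Uh\|_{\cS}\le C$, and
$U\le\varepsilon_j^{-1/8}$ on $D_j$. In each expansion, at most $Cj^2$ terms
have highest generation $j$. Hence bounds of the form
$\lesssim_j\varepsilon_j^c$ are summable.

\smallskip
\noindent\textit{Step 1. The potentials.}
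By \eqref{eq:pointwise}, \eqref{eq:S-controls}, and
Lemma~\ref{lem:potentials}(i), we have $\Pi[Un,Uh]\le C$ and
$\Pi[n,h]\le C\langle k\rangle^{-1}$. The bound for $B[Un,Un]$ now follows
from Lemma~\ref{lem:potentials}(ii).

The terms of $V_0$ that do not contain $h$ come from two sites
$x\in\Lambda_i$, $x'\in\Lambda_j$ with $i\le j$. A term
$A[F_x,F_{x^\perp}]$ occurs in $V_0$ only outside $D(\zeta x,1)$, where it is
$\lesssim_j\varepsilon_j\langle k\rangle^{-1}$ by
Lemma~\ref{lem:potentials}(iii). Every other term is
$\lesssim_j\varepsilon_i\varepsilon_j$. For $|k|\ge2R_j$, it is also
\[
 \lesssim_jX(N_x)\,IN_{x'}\lesssim_j
 \frac{\varepsilon_j\ell_j}{\varepsilon_i\ell_i|k|}
 \le\frac{\varepsilon_j}{\varepsilon_i|k|}.
\]
Taking the geometric mean, we see that each term is
$\lesssim_j\varepsilon_j\langle k\rangle^{-1/2}$ for all $k$. This proves
\eqref{eq:V0}.

\smallskip
\noindent\textit{Step 2. The gain terms.}
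The first bound in \eqref{eq:linear} follows from \eqref{eq:duality} and
\eqref{eq:V0}. For the second, dominate $f$ and $h$ by sums of atoms and use
\eqref{eq:SSS} and Lemma~\ref{lem:gain}.

Each term of $S_j$ contains a factor $F_x$ with $x\in\Lambda_j$. By
\eqref{eq:self}, the term $\mathbf1_{Q_x^c}G[F_x,F_x,F_x]$ is
$\lesssim_ja_jH_je^{-j^4}\mathbf1_{D(x,1)}$. Lemma~\ref{lem:gain} applies to
all the other terms. Together with \eqref{eq:weights} for $Y=U$, this gives
the last two bounds in \eqref{eq:Sj}. On $Q_x$, we have
$\Pi[n,n]=V_0+P_{j-1}+4B[n,n]\lesssim_j1$. Hence \eqref{eq:duality} gives
\[
 \|S_j\|_1\le\sum_{x\in\Lambda_j}\int F_x\,\Pi[n,n]\,dk\lesssim_ja_j\ell_j .
\]
Since $\dist(Q_x,Q_{x^\perp})\ge1$, (R1) and (R2) give
$\int hA[F_x,F_{x^\perp}]\le\|F_x\|_1\|F_{x^\perp}\|_1X(h)$. This proves the
first bound in \eqref{eq:Ph}. The second follows from \eqref{eq:rate},
\eqref{eq:H3}, and $U\ge U(R_j)$ on $D_{j+1}$.

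\smallskip
\noindent\textit{Step 3. The weighted wave action.}
By \eqref{eq:weights}, \eqref{eq:duality}, and \eqref{eq:V0},
\[
 \int WG[n,n,n]\,dk\le2e\int Wn\,B[n,Un]\,dk\le C\int Wn\,dk .
\]
On $D_{j+1}$, $n=h+\sum_{y\in\Lambda_{j+1}}F_y$. Thus
$\int WP_jn\lesssim_jW(2R_j)\ell_j$, which is summable by \eqref{eq:scales}.
It follows that $\int W|\partial_tn|\le C\int Wn+C$. Gronwall's inequality
and \eqref{eq:data-close} prove \eqref{eq:moment}.
\end{proof}

\subsection{The remainder near a seed}\label{sec:separation}
The potential $P_j$ can amplify the remainder by a factor as large as
$\ell_j^{-\omega_j}$. The next estimate shows that the remainder nevertheless
stays small.

\begin{proposition}\label{prop:seed}
For every $j\ge J$, $\|\mathbf1_{D_{j+1}}h\|_{\cS}\lesssim_j\varepsilon_j$.
\end{proposition}
\begin{proof}
Fix $j$ and set
\[
 \ell=\ell_j,\qquad\varepsilon=\varepsilon_j,\qquad a=a_{j+1},\qquad
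 \sigma=R_j^{0.99},\qquad g=h+\sum_{i\le j}\sum_{x\in\Lambda_i}F_x .
\]
Then $g\le n$ and $\|g\|_{\cS}\le\ell^{-2}$. We call a function
\emph{negligible} if its $\cS$-norm is at most $\ell^2a(0)$. Since
$a(0)\ge e^{-j^{7/2}}$, any function with $\cS$-norm at most
$\ell^{-C}e^{-j^4}$ is negligible. By \eqref{eq:SSS}, this applies to
$Ce^{-j^4}\Gamma[g,g,g]$.

\smallskip
\noindent\textit{Step 1. Localizing weights.}
For $m\ge0$, define
\[
 \psi_m(k)=\min\bigl\{1,\exp\bigl(\sigma^{-1}\dist(k,\zeta^jZ_m)
 -4^{m+1}j^4\bigr)\bigr\},\qquad
 \psi_*(k)=e^{-\dist(k,D_{j+1})/\sigma}.
\]
Their logarithms are Lipschitz with constant $1/\sigma$. By \eqref{eq:omega},
$\psi_{m_j+1}=1$ on $D_{j+1}$, and therefore $\psi_*\le\psi_{m_j+1}$.

Let $(\psi,\psi')$ be either $(\psi_m,\psi_{m-1})$ with $m\ge1$, or
$(\psi_*,\psi_{m_j})$. Then
\begin{gather}
 \psi,\psi'\le e^{-j^4}\quad\text{on }\supp\bar n\cup\bigcup_{i\le j}D_i,
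 \label{eq:psi-small}\\
 \psi(k_1+k_2-k_3)\le e^{-j^4}+\psi'(k_1)+\psi'(k_2)+\psi'(k_3).
 \label{eq:psi-sum}
\end{gather}
Indeed, the set in \eqref{eq:psi-small} lies within distance $\sigma$ of
$\zeta^jZ$. For \eqref{eq:psi-sum}, suppose that $\psi_{m-1}(k_l)<1$ for
$l=1,2,3$. Then $k_1+k_2-k_3$ lies within distance $3\cdot4^mj^4\sigma$ of
$\zeta^jZ_m$, so $\psi_m\le e^{-j^4}$ at that point.

\smallskip
\noindent\textit{Step 2. A localized Duhamel inequality.}
By \eqref{eq:flat} and \eqref{eq:V0},
$\exp\int_s^{s_1}(V_0+P_j)\le Ca(s_1)/a(s)$ for $s\le s_1\le t$. Hence
\eqref{eq:h} gives
\begin{equation}\label{eq:duhamel}
 \frac{\psi h(s_1)}{a(s_1)}\le\frac{C\psi\bar n}{a(0)}
 +C\int_0^{s_1}\psi\Bigl(S+\sum_{i\ne j}P_ih\Bigr)\frac{ds}{a(s)} .
\end{equation}
By \eqref{eq:psi-small} and \eqref{eq:Ph}, the functions $\psi\bar n$ and
$\psi\sum_{i<j}P_ih$ are negligible.

We have $S\le G[g,g,g]+\sum_{i>j}S_i$. In $G[g,g,g]$, consider first the
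rectangles with a side of length at most $\sigma$. On these,
$\psi(k)\le e\psi(k_1)+e\psi(k_2)$. On the other rectangles, we use
\eqref{eq:psi-sum}. By \eqref{eq:psi-small}, $\psi g\le\psi h+e^{-j^4}g$, and
likewise for $\psi'$. Consequently,
\begin{equation}\label{eq:split}
 \psi\Bigl(S+\sum_{i\ne j}P_ih\Bigr)\le CG[\psi h,n,n]
 +\Gamma^\sigma[\psi'h,g,g]+\sum_{i>j}(S_i+\psi P_ih)+E,
\end{equation}
where $E$ is negligible.

For $i>j$, we have $a_i\le\bar a_ia$. If $a>1$, this follows from
\eqref{eq:H1}. If $a\le1$, it follows from \eqref{eq:dormant} and
$a_i(0)\le a(0)$. Thus \eqref{eq:Sj} and \eqref{eq:Ph} give
\begin{equation}\label{eq:later}
 \sum_{i>j}\|S_i+P_ih\|_1\lesssim_j\ell_{j+1}a,\qquad
 \sum_{i>j}\|S_i\|_{\cS}\lesssim_j\varepsilon a,\qquad
 \sum_{i>j}\|P_ih\|_{\cS}\le Ca .
\end{equation}

\smallskip
\noindent\textit{Step 3. Rectangles with long sides.}
We claim that, for every $f\ge0$,
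\begin{align}
 \|\Gamma^\sigma[f,g,g]\|_{\cS}&\lesssim_j(\varepsilon\ell)^{-1}\|f\|_1,
 \label{eq:claim-S}\\
 \|\Gamma^\sigma[f,g,g]\|_1&\lesssim_j\ell^{1/1000}\|f\|_1
 +\ell^{7/4}\|f\|_{\cS}.\label{eq:claim-L1}
\end{align}
Expand both copies of $g$. For the terms containing $h$, \eqref{eq:claim-S}
follows from \eqref{eq:long-S} and Lemma~\ref{lem:potentials}(i). The terms
with the same needle twice vanish. For two distinct needles, we use
\eqref{eq:two-needles} in the appendix.

For \eqref{eq:claim-L1}, let $g'$ and $h'$ be the restrictions of $g$ and $h$
to $\{|k|>\sigma/2\}$. The two vertices carrying $g$ are more than $\sigma$
apart, so $\Gamma^\sigma[f,g,g]\le2\Gamma^\sigma[f,g',g]$. Since
$(0.99\log|\zeta|)^3/6>1/500$, \eqref{eq:moment} gives
\[
 \|g'\|_1\le C/W(\sigma/2)\le\ell^{1/500}.
\]
We now apply \eqref{eq:long-L1}, with the arguments in a suitable order.
First, $\|\Gamma^\sigma[f,g',h]\|_1\le C\ell^{1/500}\|f\|_1$. Next, for
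$x\in\Lambda_i$ with $i\le j$,
\[
 \|\Gamma^\sigma[f,h',F_x]\|_1\lesssim_j
 \min\Bigl\{\varepsilon_i\ell_i,
 \frac{\ell^{1/500}}{\varepsilon_i\ell_i}\Bigr\}\|f\|_1
 \le\ell^{1/1000}\|f\|_1 .
\]
It remains to consider $\Gamma^\sigma[f,F_{x'},F_x]$, where
$x'\in\Lambda_{i'}$ and $Q_{x'}$ meets $\{|k|>\sigma/2\}$. Then
$i'\ge0.99j-4$, so $\ell_{i'}\le\ell^{0.96}$. If $\ell_i\ge\ell^{0.8}$, its
$L^1$ norm is at most
\[
 C\|f\|_1\|F_{x'}\|_1\|F_x\|_{\cS}
 \lesssim_j\varepsilon^{-1}\ell^{0.16}\|f\|_1\le\ell^{0.1}\|f\|_1 .
\]
If $\ell_i<\ell^{0.8}$, it is at most
$C\|F_x\|_1\|F_{x'}\|_1\|f\|_{\cS}\lesssim_j\ell^{1.76}\|f\|_{\cS}$. This
proves \eqref{eq:claim-L1}.

\smallskip
\noindent\textit{Step 4. Iteration.}
Define
\[
 \|f\|_\sharp=\|f\|_1+\ell^{3/2}\|f\|_{\cS},\qquad
 y_m=\sup_{s\le t}\frac{\|\psi_mh(s)\|_\sharp}{a(s)} .
\]
Step~3 gives
$\|\Gamma^\sigma[f,g,g]\|_\sharp\lesssim_j\ell^{1/1000}\|f\|_\sharp$. Take
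this norm in \eqref{eq:duhamel}, with $(\psi,\psi')=(\psi_m,\psi_{m-1})$, and
use \eqref{eq:split}. By \eqref{eq:linear}, the term $G[\psi h,n,n]$ is
removed by Gronwall's inequality at the cost of a factor $C$. Since
$\ell^{3/2}\le\ell_{j+1}$, \eqref{eq:later} yields
\[
 y_m\le\ell^{1/2000}y_{m-1}+(j!)^C\ell_{j+1},
\]
with $C$ independent of $m$. By \eqref{eq:H3}, $y_0\le C\ell^{-\omega_j}$.
After $m_j=10^4\omega_j$ steps, we obtain
\begin{equation}\label{eq:ym}
 y_{m_j}\le C\ell^{4\omega_j}+2(j!)^C\ell_{j+1}\lesssim_j\ell_{j+1}.
\end{equation}

Finally, take the $\cS$-norm in \eqref{eq:duhamel}, with
$(\psi,\psi')=(\psi_*,\psi_{m_j})$. For $i>j$, the support of $P_i$ is at
distance at least $cR_j\ge j^4\sigma$ from $D_{j+1}$. Hence
$\psi_*\sum_{i>j}P_ih$ is negligible. Using \eqref{eq:split},
\eqref{eq:linear}, \eqref{eq:later}, \eqref{eq:claim-S}, \eqref{eq:ym}, and
Gronwall's inequality, we find
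\[
 \sup_{s\le t}\frac{\|\psi_*h(s)\|_{\cS}}{a(s)}
 \lesssim_j\varepsilon+\frac{\ell_{j+1}}{\varepsilon\ell}
 \le\varepsilon+\varepsilon^2 .
\]
Since $\psi_*=1$ on $D_{j+1}$ and $a\lesssim_j1$, the proposition follows.
\end{proof}

\section{Finite-time blow-up}\label{sec:blowup}

\subsection{Closing the bootstrap}
No amplitude after the first can reach its upper bound, because the next
amplitude would have exceeded its own bound earlier. On the other hand, the
first generation forces exponential growth of the second. This limits the
lifespan.

\begin{proposition}\label{prop:bootstrap}
If $J$ is sufficiently large, then every $t\in[0,T^*)$ is admissible, and
$T^*\le1/(2J)$.
\end{proposition}
\begin{proof}
\noindent\textit{Step 1. Strict inequalities.}
Let $t$ be admissible. By \eqref{eq:rate}, $\kappa_J\bar a_J^2t\le J^4$, so
$t\le1/(2J)$.

Suppose that $a_j(t)=\bar a_j$ for some $j>J$. By \eqref{eq:rate} for
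generations $j-1$ and $j$,
\[
 \tfrac12\bar a_j^2\le a_j(t)^2-a_j(0)^2
 =2\int_0^t\lambda_{j-1}a_j^2\,ds
 \le\frac{6\kappa_{j-1}}{\kappa_j}\,\bar a_{j-1}^2\int_0^t\lambda_j\,ds
 \le8j^4\bar a_{j-1}^2 .
\]
This contradicts $\bar a_j^2=j^6\bar a_{j-1}^2$. Thus \eqref{eq:H1} is strict
for $j>J$.

For $x\in\Lambda_j$, we have $V=V_0+P_{j-1}$ on $Q_x$. By \eqref{eq:flat} and
\eqref{eq:V0}, the integral in \eqref{eq:H2} is at most
$CR_j^{-1/2}+Cj^{-24}<j^{-21}$.

Write $\partial_th=V_0h+\sum_jP_jh+S$. By Proposition~\ref{prop:seed} and
\eqref{eq:scales}, $\|UP_jh\|_{\cS}\lesssim_j\varepsilon_j^{7/8}$. By
\eqref{eq:SSS}, \eqref{eq:weights}, and \eqref{eq:Sj}, $\|US\|_{\cS}\le C$.
Since $|V_0|\le C$, Duhamel's formula gives
\[
 \sup_{s\le t}\|Uh(s)\|_{\cS}\le e^{C/J}\bigl(\|U\bar n\|_{\cS}+C/J\bigr).
\]
Hence \eqref{eq:H3} is also strict.

\smallskip
\noindent\textit{Step 2. Continuation.}
The admissible times form an interval that contains $0$ and is closed in
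$[0,T^*)$. Let $t$ be admissible and fix $t'\in(t,T^*)$. Since $n$ is bounded
in $\cB$ on $[0,t']$, \eqref{eq:pointwise} and \eqref{eq:S-controls} give
$\Pi[n,n]\le C'\langle k\rangle^{-1}$ there, with $C'$ depending on $n$ and
$t'$. Consequently,
\[
 \sup_{Q_x}|V|+\lambda_{j-1}\le CC'/R_j,\qquad x\in\Lambda_j .
\]
It follows that \eqref{eq:H1} and \eqref{eq:H2} hold up to time $t'$ for all
but finitely many $j$. Apart from the identity $a_J\equiv\bar a_J$, the
finitely many remaining conditions are strict at $t$, so they persist for a
short time. The interval is therefore also open in $[0,T^*)$. Thus every
$t<T^*$ is admissible, and Step~1 gives $T^*\le1/(2J)$.
\end{proof}

\subsection{Proof of the blow-up theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $J>1/\eta$ sufficiently large, and let $n_0$ be given by
\eqref{eq:data}. By \eqref{eq:data-close} and
Proposition~\ref{prop:bootstrap}, $\int W|n_0-\bar n|<\eta$ and $T^*<\eta$.
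All estimates of Section~\ref{sec:density} hold on $[0,T^*)$.

We first show that every amplitude exceeds one before time $T^*$. Suppose
instead that $a_j\le1$ on $[0,T^*)$ for some $j$. By \eqref{eq:dormant} and
\eqref{eq:H1}, all amplitudes are then at most $\bar a_j$. By \eqref{eq:rate}
and \eqref{eq:V0}, $V$ is bounded on $[0,T^*)\times\R^2$. Moreover,
\eqref{eq:weights} and \eqref{eq:V0} give
\[
 W^2G[n,n,n]\le2e\|n\|_{\cB}\,B[Un,n]\le C\|n\|_{\cB}.
\]
By Gronwall's inequality, $\|n\|_{\cB}$ is bounded on $[0,T^*)$. This
contradicts Proposition~\ref{prop:local}.

Since $a_j$ is nondecreasing, there is $t_j<T^*$ such that $a_j>1$ on
$(t_j,T^*)$. For these times, \eqref{eq:shape} gives $n\ge H_j/4$ on
$\{\varphi_x\ge1/2\}$, $x\in\Lambda_j$. This set has area at least
$c\ell_jw_j$. Hence
\[
 \liminf_{t\uparrow T^*}\|n(t)\|_{L^p}\ge cH_j(\ell_jw_j)^{1/p}
 =c\,\varepsilon_j^{2/p-1}\ell_j^{3/p-2}.
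\]
For $p>3/2$, the right-hand side tends to infinity with $j$. This proves (i).

By \eqref{eq:moment}, $t\mapsto n(t)$ is Lipschitz from $[0,T^*)$ to
$L^1(W\,dk)$, so it has a limit $n^*$ in this space. Wave action and energy
are conserved on $[0,T^*)$ by (R1), and they pass to the limit because
$\langle k\rangle^2\le CW$. This proves (ii).
\end{proof}

\appendix

\section{Proofs of kernel estimates}\label{app:kernel}

We use two facts about a box $Q_x$ with $x\in\Lambda_j$. First, a chord
making an angle $\vartheta$ with $\nu_x$ has length at most
\begin{equation}\label{eq:chord}
 Cj^4\min\{\ell_j,w_j/|\sin\vartheta|\}.
\end{equation}
Second, in the setting of (R2), the function $\tau\mapsto p\cdot\nu_x^\perp$
has derivative of modulus $|(p-p')\cdot\nu_x|/|p-p'|$. Unless it is constant,
it takes each value at most twice. Hence, for fixed $c>0$,
\begin{equation}\label{eq:crossing}
 \int N_x(p)\,\mathbf1_{\{|(p-p')\cdot\nu_x|\ge c|p-p'|\}}\,d\tau
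 \le Cj^4H_jw_j\lesssim_j\varepsilon_j .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:focus}]
We omit the index $j$ from $\ell_j,w_j,H_j,r_j$. Take $y$ as the origin and
$-\nu_x,\nu_x^\perp$ as coordinate vectors. By Lemma~\ref{lem:geometry}(i),
$x=(r,0)$ and $x^\perp=(0,3r)$. Write $k=\xi=(\xi_1,\xi_2)$ and
\[
 k_1=(r+u,v)\in Q_x,\qquad k_2=(v',3r+u')\in Q_{x^\perp},
\]
where $|u|,|u'|\le j^4\ell$ and $|v|,|v'|\le j^4w$. Then
$A[f,g](k)=\iint f(k_1)g(k_2)\delta(\Phi)\,dk_1dk_2$, with
\begin{equation}\label{eq:phase}
 \Phi=\beta_1(v'-\xi_1)+\beta_2(v-\xi_2),\qquad
 \beta_1=r+u-\xi_1,\quad\beta_2=3r+u'-\xi_2 .
\end{equation}
For $|\xi|\le1$, we have $\beta_1=r+O(1)$ and $\beta_2=3r+O(1)$. Integrating
the delta function in $v$ and using $H^2\ell^2w=1$ proves (i). With
$\gamma=\beta_1\xi_1+\beta_2\xi_2$, the same integration gives
\begin{equation}\label{eq:focus-formula}
 A[\varphi_x,g](k)=\iiint\frac1{\beta_2}\,\chi\Bigl(\frac u\ell\Bigr)
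 \chi\Bigl(\frac{\gamma-\beta_1v'}{\beta_2w}\Bigr)g(k_2)\,du\,du'dv' .
\end{equation}

For $g=\varphi_{x^\perp}$, the integral in $v'$ is a convolution of two even
functions that are nonincreasing on $[0,\infty)$. For fixed
$\beta_1,\beta_2$, it is therefore largest at $\gamma=0$. If $\gamma$ is
replaced by $0$, then $H^2$ times \eqref{eq:focus-formula} equals
$(1+O(1/r))\kappa_j$, where
\[
 \kappa_j=\frac1{3r}\Bigl(\int\chi\Bigr)^2\int\chi(s/3)\chi(s)\,ds .
\]
Since $\gamma=0$ at $k=y$, this proves (ii).

If $k\in Q_y$, then $|\xi|\lesssim_j\ell_{j+1}$. The vector $(r,3r)$ is
perpendicular to $\nu_y$ by Lemma~\ref{lem:geometry}(i), so
$|r\xi_1+3r\xi_2|\lesssim_jw_{j+1}$. Consequently,
\[
 |\gamma|\lesssim_jw_{j+1}+\ell\,\ell_{j+1}\le2\varepsilon_jw .
\]
Between $y$ and $k$, the numbers $\beta_1,\beta_2$ change by at most $|\xi|$.
The integrand in \eqref{eq:focus-formula} therefore changes by
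$\lesssim_j\varepsilon_j$. The domain has volume
$8j^{12}\ell^2w=8j^{12}H^{-2}$, which proves (iii) for $A[\varphi_x,g]$. For
$A[g,\varphi_{x^\perp}]$, integrate the delta function in $v'$ instead.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:potentials}]
The box $Q_x$ has area $4i^8\ell_iw_i$ and lies in a disc of radius
$2i^4\ell_i$. This gives the first two bounds in (i). By \eqref{eq:chord} and
polar coordinates, $IN_x\le Ci^4H_iw_i\log(\ell_i/w_i)\lesssim_i\varepsilon_i$.
For $|k|\ge2R_i$, we also have $IN_x\le C\|N_x\|_1/|k|$. This proves (i).

For (ii), we distinguish three cases.

\smallskip
\noindent\textit{Case 1. $x'=\pm x$.}
The boxes are parallel. For fixed $\theta$, bound the integrals in $s$ and
$s'$ successively by \eqref{eq:chord}. This gives
\[
 \Pi[N_x,N_{x'}]\lesssim_jH_j^2\int_0^\pi
 \min\Bigl\{\ell_j,\frac{w_j}{|\sin\vartheta|}\Bigr\}
 \min\Bigl\{\ell_j,\frac{w_j}{|\cos\vartheta|}\Bigr\}\,d\vartheta
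 \lesssim_j\varepsilon_j^2 .
\]

\smallskip
\noindent\textit{Case 2. $x,x'$ are partners.}
In $B[N_x,N_{x'}](k)$, fix $k_1\in Q_x$. Then $k_3$ runs along a line through
$k_1$. If this line meets $Q_{x'}$, its direction is close to that of $x-x'$.
By Lemma~\ref{lem:geometry}(ii), it makes an angle at least $c$ with
$\nu_{x'}$. Hence
$B[N_x,N_{x'}]\lesssim_j\varepsilon_jIN_x\lesssim_j\varepsilon_j^2$. The same
argument applies with $x$ and $x'$ exchanged.

\smallskip
\noindent\textit{Case 3. $i<j$.}
If $|k-x'|\ge1$, then \eqref{eq:pointwise}, (i), and \eqref{eq:scales} give
\[
 \Pi[N_x,N_{x'}](k)\le CX(N_x)\|N_{x'}\|_1
 \lesssim_j\frac{\varepsilon_j\ell_j}{\varepsilon_i\ell_i}
 \le\varepsilon_i^2\varepsilon_j .
\]
If $|k-x'|<1$, apply (R2) with $z\in Q_x$ and $p\in Q_{x'}$. The vector
$p-p'$ equals $\pm(k-z)$ or $2p-k-z$. In either case it is
$\pm(x'-x)+O(1)$. By Lemma~\ref{lem:geometry}(ii), \eqref{eq:crossing}
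applies to $N_{x'}$, and
$\Pi[N_x,N_{x'}](k)\lesssim_j\varepsilon_j\|N_x\|_1
\lesssim_j\varepsilon_i\varepsilon_j$.

\smallskip
For (iii), use the coordinates in \eqref{eq:phase} for generation $i$. If
$|\xi|\le4i^4w_i$, the bound follows from Lemma~\ref{lem:focus}(i). Otherwise
one of the derivatives $\partial_u\Phi=v'-\xi_1$ and
$\partial_{u'}\Phi=v-\xi_2$ has modulus at least $|\xi|/4$ on the whole
domain. Integrating the delta function in that variable gives
$A[N_x,N_{x^\perp}]\le Ci^{12}H_i^2\ell_iw_i^2/|\xi|$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
\noindent\textit{Step 1. Two distinct needles.}
Let $x\in\Lambda_i$ and $x'\in\Lambda_j$ be distinct, with $i\le j$. We first
prove that, for every $f\ge0$,
\begin{equation}\label{eq:two-needles}
 \|\Gamma[N_x,N_{x'},f]\|_{\cS}
 \lesssim_j\frac{\varepsilon_j}{\varepsilon_i\ell_i}\|f\|_1 .
\end{equation}
We may assume that $f$ is supported in a square of side $\ell_i$. Then
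$\Gamma[N_x,N_{x'},f]$ is supported in three discs of radius $Ci^4\ell_i$.
Apply (R2) with $z$ the vertex carrying $f$, $p\in Q_{x'}$, and $p'\in Q_x$.
We have $|z-k|=|p-p'|\ge1$. By Lemma~\ref{lem:geometry}(ii) and
\eqref{eq:crossing}, $\Gamma[N_x,N_{x'},f]\lesssim_jH_i\varepsilon_j\|f\|_1$.
Since $H_i\ell_i=(\varepsilon_i\ell_i)^{-1}$, this proves
\eqref{eq:two-needles}.

If the third function is an atom of radius $\rho\le\varepsilon_i\ell_i$, the
lemma follows from \eqref{eq:two-needles}. If $\rho>\varepsilon_i\ell_i$, we
use $\Gamma\le\rho^{-1}\Pi[N_x,N_{x'}]$ on three discs of radius
$\rho+Ci^4\ell_i$. The terms covered by Lemma~\ref{lem:potentials}(ii)
contribute
\[
 \lesssim_j(1+\ell_i/\rho)\,\varepsilon_i\varepsilon_j\le2\varepsilon_j .
\]
For partners, we also need Lemma~\ref{lem:potentials}(iii). By a dyadic
decomposition, the restriction of $(w_j+|k-y|)^{-1}$ to any disc of radius
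$2$ has $\cS$-norm at most $Cj^3$. The remaining term therefore contributes
$\lesssim_j\rho^{-1}\varepsilon_j^2\ell_j\le\varepsilon_j$.

For three envelopes, label the sites $x,x',x''$, of generations $i,i',i''$,
so that $i$ is the lowest generation and $x'\ne x$. With
$j=\max\{i',i''\}$, \eqref{eq:two-needles} gives the bound
\[
 \lesssim_j\frac{\varepsilon_{i'}\varepsilon_{i''}\ell_{i''}}
 {\varepsilon_i\ell_i}\le\varepsilon_j .
\]

\smallskip
\noindent\textit{Step 2. Reduction for a single site.}
Suppose now that only one site $x\in\Lambda_j$ occurs. We omit the indices
$x$ and $j$. Let $\rho$ be the largest radius of the atoms, and set
$r=\rho+j^4w$. Each of the three terms $G$ in $\Gamma$ is supported in a box
parallel to $\nu$, of width $Cr$ and length at most $C$. By
\eqref{eq:pointwise} and Lemma~\ref{lem:potentials}, bounding the largest
atom by $1/\rho$ gives $G\lesssim_j\varepsilon/\rho$, while bounding one
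envelope by $H$ gives $G\lesssim_j\varepsilon/w$. Thus
$G\lesssim_j\varepsilon/r$.

It suffices to find, for each term, a point $y_0$ such that
\begin{equation}\label{eq:decay}
 G(k)\lesssim_j\frac{\varepsilon}{|(k-y_0)\cdot\nu|}
 \qquad\text{when }|(k-y_0)\cdot\nu|\ge10r .
\end{equation}
Indeed, cutting the box into pieces of length $r$ then gives
\[
 \|G\|_{\cS}\lesssim_j\varepsilon\sum_{0\le l\le C/r}(1+l)^{-1}
 \lesssim_j\varepsilon .
\]

\smallskip
\noindent\textit{Step 3. The same needle twice and one atom.}
Let $y_0$ be the center of the atom $\alpha$, and apply (R2) with $z$ the
vertex carrying $\alpha$. The points $p,p'\in Q$ satisfy
$|p-p'|=|z-k|\ge|k-y_0|/2\ge5r$ and $|(p-p')\cdot\nu^\perp|\le2r$. Hence
\eqref{eq:crossing} gives $\int N(p)N(p')\,d\tau\lesssim_jH\varepsilon$.
Since $z=\pm k\pm p\pm p'$ with fixed signs, $z$ lies in a strip of width
$4j^4w$, on which $\alpha$ has integral at most $8j^4w$. Therefore
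$G(k)\lesssim_j\varepsilon^2/|k-y_0|$, which implies \eqref{eq:decay}.

\smallskip
\noindent\textit{Step 4. One needle and two atoms.}
Let the atoms $\alpha,\alpha'$ have centers $y,y'$. By symmetry, it is enough
to consider $G[N,\alpha,\alpha']$ and $G[\alpha,\alpha',N]$.

For the first term, take $y_0=y$. Since $k_2\in D(y,\rho)$, the angle
$\theta$ lies in a set of measure at most $C\rho/|k-y|$. On this set,
\[
 |\mathrm ie^{\mathrm i\theta}\cdot\nu|\ge\frac{|(k-y)\cdot\nu|}{2|k-y|}.
\]
For fixed $\theta$ and $s$, we have
$\int\alpha(k_2)\alpha'(k_3)\,ds'\le2/\rho$. By \eqref{eq:chord},
$\int N(k_1)\,ds\lesssim_j\varepsilon|k-y|/|(k-y)\cdot\nu|$. Multiplying the
three bounds gives \eqref{eq:decay}.

For the second term, take $y_0=(y+y')/2$ and apply (R2) with $z=k_3$. The
integral of $\alpha\alpha'$ in $\tau$ is at most $2\pi/\rho$. The vertex $z$
lies in $D(2y_0-k,2\rho)$, so $|z-k|\ge|k-y_0|$. The integral of $N$ over
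this disc is $\lesssim_j\varepsilon\rho$. Hence
$G(k)\lesssim_j\varepsilon/|k-y_0|$, which proves \eqref{eq:decay}.
\end{proof}

\end{document}
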